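\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}
\newtheorem*{theoremD}{Theorem D}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Aecodim}{\mathcal A_e\text{-}\mathrm{codim}}
\newcommand{\sgn}{\mathrm{sgn}}
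\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\gr}{gr}
\numberwithin{equation}{section}

\title[The range of Mond's conjecture]{The exact range of Mond's conjecture in each corank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, for every corank, the nice dimensions $(n,n+1)$ in which Mond's conjecture holds. In corank two it is true for $n\le7$ and false for $8\le n\le14$. In each corank at least three it is true for $n\le5$ and false for $6\le n\le14$. In corank one it is true for all $n$. Wherever it fails, generic homogeneous germs of large pairwise coprime degrees have $\mathcal A_e$-codimension greater than their image Milnor number. The proof filters the logarithmic forms along the image of a stable map by multiple-point spaces, and computes the pieces on Hilbert schemes of points. The first obstruction comes from triple points in corank two, and from double points in corank three.
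\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The Tjurina number of an isolated hypersurface singularity never exceeds its Milnor number, and the two agree in the quasihomogeneous case. Mond \cite{Mon91} proposed a similar statement for an $\cA$-finite germ $f:(\C^n,0)\to(\C^{n+1},0)$ in Mather's nice dimensions, that is, for $n\le14$. The image of a stable perturbation of $f$ is homotopy equivalent to a wedge of $\mu_I(f)$ spheres of dimension $n$, and the conjecture reads
\[
\Aecodim(f)\le\mu_I(f),\qquad\text{with equality if $f$ is quasihomogeneous.}
\]
Corank-one germs always have stable perturbations, so for them the question makes sense for every $n$.

The cases $n=1,2$ are due to Mond and to de Jong and van Straten \cite{Mon95,Mon91,dJvS}. Fern\'andez de Bobadilla, Nu\~no-Ballesteros and Pe\~nafort Sanchis \cite{FNP} related the conjecture to the Cohen--Macaulay property of a Jacobian module, and reduced it to examples of unbounded multiplicity. Rim\'anyi \cite{Rim} recently used this reduction to prove it for corank-one monogerms with $n=3$, and discussed the obstacles to raising either the dimension or the corank. We determine how far both can be raised.

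\subsection{Results}
The corank of a multigerm is the largest corank of its branches.

\begin{maintheorem}
Let $1\le c\le n$, and assume that $n\le14$ or $c=1$. Mond's conjecture holds for all $\cA$-finite germs $(\C^n,0)\to(\C^{n+1},0)$ of corank $c$ if and only if
\[
c=1,\qquad\text{or}\qquad c=2\text{ and }n\le7,\qquad\text{or}\qquad n\le5 .
\]
In these cases it holds for all multigerms of corank at most $c$. In every other case there is a quasihomogeneous monogerm $f$ of corank $c$ with $\Aecodim(f)>\mu_I(f)$.
\end{maintheorem}

Let $X$ be the image of a stable unfolding of $f$. We resolve the Jacobian module of \cite{FNP} using the modules $\Omega^p(\log X)$, $p<n$, so that the problem becomes one about their depth. The $k$-fold points contribute to $\Omega^p(\log X)$ through alternating $(p-k)$-forms, which we compute on the Hilbert scheme of $k$ points in $\C^c$. For $c=2$ the first class that lowers the depth is a $4$-form class on the triple-point space. It occurs at $p=7$, hence at $n=8$. For $c=3$ it is a $3$-form class on the double-point space, which occurs at $p=5$, hence at $n=6$.

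Several ingredients have earlier sources. The depth argument descends from that of Damon and Mond for discriminants \cite{DM}. The bound $\pd\Omega^p(\log X)\le p$ is the tameness condition, used with similar complexes in \cite{CDFV,Wal}. Our filtration is a coherent version of the alternating multiple-point resolution of Goryunov and Mond \cite{GM}. We use Stapleton's description of logarithmic fields on Hilbert schemes \cite{Sta}. The passage to germs of high degree follows \cite[\S7]{FNP}, and generic homogeneous germs of coprime degrees appear in corank one in \cite{Rim}.

Section~\ref{sec:setting} states the results in detail, and Section~\ref{sec:inputs} lists what we quote. Sections~\ref{sec:local}--\ref{sec:filtration} contain the computations on Hilbert schemes and the filtration. Sections~\ref{sec:A} and~\ref{sec:B} prove the two theorems on logarithmic forms. Sections~\ref{sec:C} and~\ref{sec:D} deduce the two halves of the Main Theorem.

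\section{Setting and main results}\label{sec:setting}

Let $F:S\to T$ be a stable multigerm with $\dim T=\dim S+1=N$. Let $G$ be a reduced equation of its image $X$. Saito's reflexive module $\Omega^p(\log X)$ consists of the meromorphic $p$-forms $\omega$ for which $G\omega$ and $G\,d\omega$ are holomorphic. Put
\[
p_1=\infty,\qquad p_2=7,\qquad p_c=5\quad(c\ge3).
\]

\begin{theoremA}
If $F$ has corank at most $c$, then $\pd\Omega^p(\log X)\le p$ for all $p<p_c$.
\end{theoremA}

\begin{theoremB}
Let $c\in\{2,3\}$, $p=p_c$ and $d\gg0$. Let $F$ be a stable monogerm of sufficiently large dimension with local algebra $\C[x_1,\dots,x_c]/(x_1^d,\dots,x_c^d)$. Then $\depth\Omega^p(\log X)_\fp=2$ for some prime $\fp\ni G$ of height at least $p+2$.
\end{theoremB}

For a reduced equation $g$ of the image of $f$, with Jacobian ideal $J(g)$, write
\[
\kappa(g)=\dim_\C\big(J(g)+(g)\big)/J(g).
\]
If $f$ is equivalent to a quasihomogeneous germ, the Euler field shows that $\kappa(g)=0$ for every choice of $g$.

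\begin{corollaryC}
Let $f$ be an $\cA$-finite multigerm from $\C^n$ to $\C^{n+1}$ of corank at most $c$, with $2\le n\le p_c$. Then $\mu_I(f)=\Aecodim(f)+\kappa(g)$.
\end{corollaryC}

\begin{theoremD}
Let $2\le c\le n$ and $p_c<n\le14$. Let $h_0,\dots,h_c$ be generic forms of sufficiently large pairwise coprime degrees in $(u,x)\in\C^{n-c}\times\C^c$. Then $h=(u,h_0,\dots,h_c)$ is $\cA$-finite, and $\Aecodim(h)>\mu_I(h)$.
\end{theoremD}

The Main Theorem follows from Corollary~C, Theorem~D and the case $n=1$ \cite{Mon95}.

\section{Preliminaries and external inputs}\label{sec:inputs}

A complex is \emph{nonpositive} if it has no cohomology in positive degrees. It is \emph{built from} given complexes if it is a finite iterated extension of direct summands of direct sums of them. On affine varieties we identify sheaves with modules.

\subsection{Stable maps}
We use the following parts of Mather's theory \cite{Mat71,MNB}.
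\begin{enumerate}[label=(M\arabic*)]
\item An unfolding is stable if its initial velocities span the extended contact normal space. A stable multigerm is determined, up to trivial factors, by its local algebras. Its target is a product of targets of stable monogerms, and $G$ is the product of their equations.
\item A finite germ is $\cA$-finite if and only if it is stable off the origin.
\item For $n\le14$, some jet space $J^l(n,n+1)$ has a closed algebraic contact-invariant subset of codimension $>n$ whose complement is a finite union of contact orbits. A map which avoids this subset and is multitransverse to these orbits is locally stable.
\item In the target of a stable map, the monogerm strata of codimension at most $8$ have algebras $A_j=\C[x]/(x^{j+1})$ (codimension $2j+1$), $III_{2,2}=\C[x,y]/(x,y)^2$ (codimension $7$), or $I_{2,2}=\C[x,y]/(x^2,y^2)$ (codimension $8$). All other algebras together occur in codimension at least $9$.
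\end{enumerate}

\subsection{The Jacobian module}
Let $f$ be an $\cA$-finite multigerm with $n\ge2$, and assume that $n\le14$ or that $f$ has corank at most one. Let $F$ be a stable unfolding of $f$ with parameters $v_1,\dots,v_r$ and remaining target coordinates $y_1,\dots,y_{n+1}$. Set
\[
J_y=(\partial G/\partial y_i)_i,\qquad J=J(G)+(G),\qquad M=J/J_y .
\]
\begin{enumerate}[label=(FNP)]
\item \cite[\S\S3--6]{FNP} The module $M$ is finite over $\cO_r=\C\{v\}$, of rank $\mu_I(f)$, and
\[
\dim_\C M/\fm_rM=\Aecodim(f)+\kappa(G|_{v=0}).
\]
The sheaf $M$ vanishes at the points of $X$ where the member $f_v$ is stable. Moreover $\pd\cO_T/J\le3$, because $\cO_T/J$ is an extension of the rings of the target double locus and of the ramification locus, which are Cohen--Macaulay of codimension $2$ and $3$, or zero.
\end{enumerate}
For corank one and $n>14$ see also \cite[\S11]{Rim}. Thus $\Aecodim(f)+\kappa\ge\mu_I(f)$, with equality exactly when $M$ is free over $\cO_r$.

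\subsection{Logarithmic forms on a resolution}
Let $Y$ be an irreducible variety of dimension $m$, and $D$ an effective Cartier divisor with smooth complement. Let $\nu:\widetilde Y\to Y$ be a log resolution which is an isomorphism off $D$, with reduced boundary $E$. The complex $K^a_Y=R\nu_*\Omega^a_{\widetilde Y}(\log E)$ does not depend on $\nu$.
\begin{enumerate}[label=(L\arabic*)]
\item $H^i_\fp(K^a_{Y,\fp})=0$ for $i<\operatorname{ht}\fp-a$. This is dual to Steenbrink's theorem that $R^q\nu_*\Omega^{m-a}(\log E)(-E)=0$ for $q>a$ \cite{Ste}.
\item $\cH^qK^a_Y=0$ for $a+q>m$ \cite[\S32]{MP}.
\item If $Y$ is smooth, $D$ is reduced and $(Y,D)$ is log canonical, then $\cH^0K_Y^a=\Omega^a(\log D)$ \cite[Thm~1.5]{GKKP}.
\item Let $\Omega^a_{\rm h}$ be the sheaf of forms in the h-topology \cite[\S\S6--7]{HJ}. For any closed pair $(Y',D')$, the relative cohomology $R\Gamma_{\rm h}(Y',D';\Omega^a_{\rm h})$ is invariant under proper maps that are isomorphisms over $Y'\setminus D'$. It vanishes for $a>\dim(Y'\setminus D')$. For $(Y,D)$ it equals $R\Gamma(\widetilde Y,\Omega^a(\log E)(-E))$.
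\item Let $D\subset\C^m$ have weighted degree $e$ for positive weights $w_i$. If $(\C^m,\alpha D)$ is klt off the origin and $\sum w_i>\alpha e$, then it is klt. The same holds with ``log canonical'' in place of ``klt''. Cones over klt log Fano pairs, polarised proportionally to the anticanonical class, are klt \cite[\S3.1]{Kol}.
\end{enumerate}

\section{Local models}\label{sec:local}

\subsection{The image of a stable map}
\begin{lemma}\label{lem:lc}
Let $F:S\to T$ be an algebraic finite stable map, and let $K^p=K^p_T$ be the complex of the pair $(T,X)$. If $p\le7$, or if $F$ has corank at most one, then $\cH^0K^p=\Omega^p(\log X)$.
\end{lemma}
\begin{proof}
The minimal stable germs with the algebras in (M4) have the following gradings.
\begin{center}
\begin{tabular}{lll}
\toprule
algebra & target weights & $\deg G$\\
\midrule
$A_j$, $j\ge1$ & $2,\dots,j+1$ and $1,\dots,j+1$ & $(j+1)^2$\\
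$III_{2,2}$ & $1,1,1,1,2,2,2$ & $8$\\
$I_{2,2}$ & $1,1,1,2,2,2,2,3$ & $12$\\
\bottomrule
\end{tabular}
\end{center}
In each row the weights add up to more than $\deg G$. By (L5), (M1) and induction on the codimension, $(T,X)$ is log canonical in codimension at most $p+1$. There (L3) applies. At primes of height at least $p+2$, the subsheaf $\cH^0K^p\subset\Omega^p(\log X)$ has depth at least two by (L1). So the quotient has no associated prime.
\end{proof}

\subsection{The discriminant of the Hilbert scheme}
Put $\A=\C^c$. Let $H_k\subset\operatorname{Hilb}^k(\A)$ be the closure of the locus of reduced subschemes, and $\gamma:H_k\to\A^{(k)}$ the map to the symmetric product. If $c\le2$ or $k\le3$, then $H_k$ is the whole Hilbert scheme and is smooth. For $c=2$ the punctual fibre has dimension $k-1$ \cite{Bri}.

Let $\cB$ be the tautological bundle of algebras, of rank $k$, and put $\cO(1)=\det\cB$. The trace makes $\cO$ a summand of $\cB^*$. The discriminant $\delta$ is a section of $\cO(-2)$, with zero divisor $\Delta$.

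Choose a smooth $S_k$-variety $\widetilde H_k$ with a proper map $\nu$ to $H_k$, containing the ordered configuration space as the complement of a simple normal crossing divisor $E$. Define
\[
K^a_k=\big(R\nu_*\Omega^a_{\widetilde H_k}(\log E)\big)^{\sgn},\qquad
\cE^a_k=\textstyle\bigwedge^a(\cB^*\otimes\A^*)\otimes\cO(1).
\]
Equivalently, $K_k^a$ is the anti-invariant part of $K^a$ for the double cover $z^2=\delta$ with the divisor $z=0$. Hence it satisfies (L1) and (L2).

Locally, $H_k$ is the product of a smooth factor and the smoothing components of the miniversal bases of the local algebras of the subscheme. The discriminant is the product of the discriminants, and $K_k^a$ satisfies the K\"unneth formula.

\begin{lemma}\label{lem:alt}
$R\gamma_*K^a_k=(\Omega^a_{\A^k})^{\sgn}$. This is a maximal Cohen--Macaulay sheaf on $\A^{(k)}$, or zero.
\end{lemma}
\begin{proof}
Let $\partial\subset\A^k$ be the union of the diagonals. Every map to $\partial$ factors h-locally through one diagonal, and is then fixed by a transposition. So the sheaf of rational vector spaces $\mathbb Q_{\rm h}(\partial)$ generated by $\partial$ has no sign component. By (L4),
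\[
R\Gamma\big(\widetilde H_k,\Omega^{ck-a}(\log E)(-E)\big)^{\sgn}=(\Omega^{ck-a}_{\A^k})^{\sgn}.
\]
Now apply Grothendieck duality over $\A^{(k)}$.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $c\ge2$. Then $K^a_k=\cE^a_k$ if $k\le3$, if $c=2$ and $k\le6$, and if $(k,a)=(4,0)$.
\end{lemma}
\begin{proof}
\emph{Step 1 (logarithmic fields).} Suppose that $c=2$ or $k\le3$. Vector fields on $\A$ give a map $\cB\otimes\A\to\Der(-\log\Delta)$. It is an isomorphism off $\Delta$. It is also one at the general point of $\Delta$, by a direct check for $k=2$. Both sheaves are reflexive, so it is an isomorphism everywhere (compare \cite{Sta}). Thus $\cE^a_k=\Omega^a(\log\Delta)(1)$. This bundle contains $\cH^0K^a_k$, with equality in codimension one.

\emph{Step 2 (the pair $(H_k,\frac12\Delta)$ is klt).} The table lists all nonreduced local algebras of length at most $6$ and embedding dimension at most $2$ \cite{Poo}. It gives the weights of the miniversal parameters, read off from a homogeneous basis of $T^1$. The number $\sigma$ is the sum of the degrees of a homogeneous basis of the algebra, so $\deg\delta=2\sigma$. In the second and third rows $0<i<a$ and $0<j<b$.
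\begin{center}
\begin{tabular}{llll}
\toprule
ideal & weights of $x,y$ & parameter weights & $\sigma$\\
\midrule
$(x^k,y)$ & $1,1$ & $2,\dots,k$ & $\binom k2$\\
$(xy,x^a,y^b)$ & $b,a$ & $a,\ b,\ ib,\ ja$ & $b\binom a2+a\binom b2$\\
$(xy,x^a+y^b)$ & $b,a$ & $a+b,\ ab,\ ib,\ ja$ & $b\binom a2+a\binom b2+ab$\\
$(x^2,xy^2,y^3)$ & $3,2$ & $1,2,2,3,3,4,4$ & $14$\\
$(x^2,y^3)$ & $3,2$ & $1,2,3,4,4,6,6$ & $21$\\
$(x^2+y^3,xy^2,y^4)$ & $3,2$ & $1,2,2,3,3,4,4,5$ & $20$\\
$(x^2,xy^2,y^4)$ & $2,1$ & $1,1,1,1,2,2,2,2,2$ & $11$\\
$(x,y)^3$ & $1,1$ & $1$ (ten times) & $8$\\
\bottomrule
\end{tabular}
\end{center}
In each row the weights are positive and add up to more than $\sigma$. Off the origin of a miniversal base, the Euler field is a nonzero element of the kernel of the Kodaira--Spencer map, so only bases of smaller dimension occur. By (L5) and induction, all these pairs are klt. (For $k\le5$ this is also contained in \cite{Sca}.)

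For $k=4$ there is one further algebra, $\C[x,y,z]/(x,y,z)^2$. By a theorem of Katz, its miniversal base is the Pl\"ucker cone over $\operatorname{Gr}(2,6)$, whose coordinates are structure constants of weight one \cite[\S3.3]{DS}. Here $\frac12\deg\delta=3$ is less than the Fano index $6$, so (L5) applies again.

In all cases the double cover is therefore klt, and has rational singularities. This proves the lemma for $a=0$.

\emph{Step 3 (all $a$).} We work on a miniversal base $\C^m$ from the table. By induction we may assume that $K^a=\Omega^a(\log\Delta)(1)$ off the origin; the right side is free by Step~1. Let $C^{a,0}$ be the cokernel of $\cH^0K^a\to\Omega^a(\log\Delta)(1)$, and put $C^{a,q}=\cH^qK^a$ for $q>0$.

On an equivariant resolution, contraction with the Euler field and multiplication by $d\delta/\delta$ have anticommutator $2\sigma\ne0$. Hence $C^{a,q}=0$ whenever $C^{a-1,q}=C^{a+1,q}=0$.

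We have $C^{a,0}=0$ for $a\le m-2$ by (L1), and for $a=m$ by rationality. So this holds for all $a$. Now let $a,q\ge1$. If $a+q<m$, then (L1) embeds $C^{a,q}$ in $H^q(\C^m\setminus0,K^a)$, which is zero since $1\le q\le m-2$. If $a+q>m$, use (L2). The case $a+q=m$ follows from its two neighbours.
\end{proof}

\section{Cohomology of tautological bundles}\label{sec:taut}

\subsection{Removing one point}
Let $c,k\ge2$, with $c=2$ or $k\le3$. Let $Z\subset H_{k-1}\times\A$ be the universal subscheme and $\cI$ its ideal. The blow-up $\rho:Y\to H_{k-1}\times\A$ of $\cI$ is the nested Hilbert scheme, and is smooth. Let $\pi:Y\to H_k$ be the other projection, and put $\cL=\cI\cO_Y$. Then
\begin{equation}\label{eq:ext}
0\to\cL\to\pi^*\cB\to\rho^*\cB\to0
\end{equation}
is exact.

For $c=2$, the scheme $Y$ is the projectivisation of $\cI$, and also of the dualising sheaf of the universal family over $H_k$. In both descriptions it is the zero scheme of a regular section on a projective bundle \cite{ES}, \cite[\S6]{MN}. The two Koszul complexes give
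\[
R\pi_*\cL^{-1}=\cB^*,\qquad R\rho_*\cL^j=\Sym^j\cI\quad(j\ge0),
\]
with derived symmetric powers. Since $\omega_\rho=\cL^{-1}$, duality gives $R\rho_*\cL^{-j}=(\Sym^{j-1}\cI)^\vee$ for $j\ge1$, where $\vee$ is the derived dual.

For $k\le3$ and any $c$, the map $\pi$ is locally the planar one times a smooth factor, so again $R\pi_*\cL^{-1}=\cB^*$. In this case the centre $Z$ is smooth.

In all these cases, for a vector bundle $\cE$ on $H_k$, we obtain
\begin{gather}
R\Gamma\big(H_k,\cE\otimes\cB^*(1)\big)=R\Gamma\big(H_{k-1}\times\A,(R\rho_*\pi^*\cE)(1)\big),\label{eq:nested}\\
R\rho_*\cL^{-j}=\cO\quad(0\le j<c),\qquad
\operatorname{cone}(\cO\to R\rho_*\cL^{-c})=\omega_Z\otimes\det\A\,[1-c].\label{eq:push}
\end{gather}
Here $\omega_Z$ is the dualising sheaf relative to $H_{k-1}$. Its direct image on $H_{k-1}$ is $\cB^*$.

\subsection{One tautological factor}
Put $P^a_k=R\Gamma(H_k,K^a_k\otimes\cB^*)$. We grade it by giving the coordinates of $\A$ weight one.

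\begin{lemma}\label{lem:P}
Let $c\ge2$, and assume $2\le k\le3$, or $c=2$ and $2\le k\le6$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $P^a_k$ is an iterated extension of $P^{a-c}_{k-1}[1-c]$ and of the modules $(\Omega^{a-j}_{\A^{k-1}})^{\sgn}\otimes\Omega^j_\A$, $0\le j\le c$, each occurring once.
\item The weight-zero part of $P^a_k$ is $\C[-j(c-1)]$ if $a=jc$ with $j\in\{k-2,k-1\}$. Otherwise it is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:ext}, the pullback of $\bigwedge^a(\cB^*\otimes\A^*)$ to $Y$ has a filtration with quotients
\[
\textstyle\rho^*\bigwedge^{a-j}(\cB^*\otimes\A^*)\otimes\bigwedge^j\A^*\otimes\cL^{-j},\qquad0\le j\le c.
\]
Apply \eqref{eq:nested}, \eqref{eq:push} and Lemmas~\ref{lem:alt} and~\ref{lem:compare}. This gives (a). The factor $\bigwedge^c\A^*$ cancels $\det\A$, so there is no shift of weights.

A form of weight zero is a constant function, and a nonzero constant on $\A^{k-1}$ is alternating only for $k=2$. Since $P^a_1=\Omega^a_\A$, part (b) follows by induction on $k$.
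\end{proof}

\begin{lemma}\label{lem:H1}
Let $a\le1$. Then $H^1(P^a_k)=0$ if $c=2$, and also if $c=3$ and $k\le5$.
\end{lemma}
\begin{proof}
Let $U\subset\A^{(k)}$ be the set of cycles with all multiplicities at most $3$. The complement of $\gamma^{-1}U$ has codimension at least $3$ in $H_k$. For $c=2$ this follows from the dimension of the punctual fibres.

For $c=3$, consider the subschemes of length $l\in\{4,5\}$ supported at the origin. Those of embedding dimension at most two depend on at most $2(l-1)$ parameters: a planar ideal, and the image of the third coordinate. The others form a point if $l=4$, and a $\mathbb P^5$ if $l=5$. So the codimension is at least $l-1\ge3$.

By (L1), $H^1(P_k^a)$ therefore embeds in $H^1(\gamma^{-1}U,K^a_k\otimes\cB^*)$. Since $a<c$, Lemmas~\ref{lem:alt} and~\ref{lem:P}(a) and the K\"unneth formula show that $R\gamma_*(K^a_k\otimes\cB^*)|_U$ is a maximal Cohen--Macaulay sheaf. Off the diagonals, which have codimension $c\ge2$, it agrees with the maximal Cohen--Macaulay sheaf $(\Omega^a_{\A^k}\otimes\C^k)^{\sgn}$, where $\C^k$ is the permutation representation. So they agree on $U$. The latter sheaf has no $H^1$ on $U$, because the complement of $U$ has codimension at least $3$.
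\end{proof}

\subsection{Several tautological factors}
\begin{lemma}\label{lem:vanish}
Assume that $c=2$ and $k+a\le6$, or that $c\ge3$, $k=2$ and $a\le2$. Then
\[
H^q\big(H_k,K^a_k\otimes(\cB^*)^{\otimes s}\big)=0\qquad\text{for }q>s\ge0 .
\]
\end{lemma}
\begin{proof}
Let $c=2$. We first show that
\begin{equation}\label{eq:m}
H^q\big(H_k,(\cB^*)^{\otimes m}(1)\big)=0\qquad\text{for }m\le4,\ q>\max(0,m-2).
\end{equation}
This is clear for $k\le1$. For $m=0$ it is relative Kodaira vanishing, since $\omega_{H_k}$ is trivial and $\cO(1)$ is $\gamma$-ample.

The Koszul complex of the two multiplication operators resolves $\omega_Z$ by sums of copies of $\cB^*$. So $\cI^\vee$ is built from the $\cB^*[-l]$ with $l\le1$. For $j\ge1$, the complex $R\rho_*\cL^{-j}$ is a summand of $(\cI^\vee)^{\otimes(j-1)}$, and is thus built from the $(\cB^*)^{\otimes(j-1)}[-l]$ with $l\le j-1$. Apply \eqref{eq:nested} to $\cE=(\cB^*)^{\otimes(m-1)}$. By \eqref{eq:ext}, $R\rho_*\pi^*\cE$ is built from $(\cB^*)^{\otimes(m-1)}$ and, if $m\ge2$, the $(\cB^*)^{\otimes(m-2)}[-l]$ with $l\le m-2$. Since $m-2\le2$, induction on $m$ proves \eqref{eq:m}.

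The lemma holds for $s=0$ by Lemma~\ref{lem:alt}. It holds for $s\ge k-1$ by the dimension of the fibres of $\gamma$. In the remaining cases $a+s\le4$. If $a\le2$, use \eqref{eq:m} with $m=a+s$. Otherwise $(k,a,s)=(3,3,1)$, and Lemma~\ref{lem:P}(a) shows that $P^3_3$ lies in degrees at most $1$.

For any $c$, the variety $H_2$ is the total space of $\cO^c\oplus\cO(-2)$ over $\mathbb P^{c-1}$, and $\cB=\cO\oplus\cO(1)$. Hence
\begin{equation}\label{eq:H2}
H^q(H_2,\cO(i))=0\qquad\text{for }q>\max(0,-i-1).
\end{equation}
The line bundles occurring in the second case have $i\ge1-a-s\ge-1-s$, which proves it.
\end{proof}

\section{The multiple-point filtration}\label{sec:filtration}

Fix $p$. Let $V$ be the space of tuples $\phi=(\phi_0,\dots,\phi_c)$ of polynomials on $\A$ of degree at most $D$, where $D\ge p$. Put $S_V=\{(x,\phi):\phi(x)=0\}$. A \emph{model} consists of an \'etale map $T\to V$, with $T$ affine and connected, and an open and closed subset $S\subset S_V\times_VT$ such that $F:S\to T$ is finite and stable.

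Up to trivial factors, every stable multigerm of corank at most $c$ occurs in a model. Indeed, for large $D$, interpolation gives a tuple $\phi$ with the prescribed local algebras at finitely many points. The map $S_V\to V$ is stable at these points by (M1). \'Etale localisation at isolated points of a fibre separates a finite piece containing exactly these points.

For $k\le p$, let $W_k\subset H_k\times T$ be the zero scheme of the section $\phi$ of $\cN=\cB^{\oplus(c+1)}$. Since $V\otimes\cO\to\cN$ is surjective, $W_k$ is smooth over $H_k$, and the Koszul complex $\bigwedge^\bullet\cN^*$ resolves $\cO_{W_k}$. Let $W'_k\subset W_k$ be the open and closed part where the subscheme lies in $S$. It is proper over $T$.

\begin{proposition}\label{prop:filtration}
There is a map $K^p\to\bar K^p$ of complexes on $T$, with compatible increasing filtrations indexed by $0\le k\le p$, which has the following properties.
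\begin{enumerate}[label=\textup{(\alph*)}]
\item $\gr_kK^p$ is built from the $R\Gamma(W'_k,K^a_k\otimes\Omega^b_{W_k/H_k})$, $a+b=p-k$.
\item $\gr_k\bar K^p$ has a filtration with quotients $R\Gamma(W'_k,K^a_k\otimes\Sym^b\cN^*)[b]$, $a+b=p-k$.
\item The fibre of $\gr_kK^p\to\gr_k\bar K^p$ is built from the $\gr_k\bar K^{p'}$, $k\le p'<p$.
\end{enumerate}
The construction commutes with automorphisms of the model that are linear on $\A$ and on $\C^{c+1}$.
\end{proposition}
\begin{proof}
The map $S\to X$ is an h-cover, so its \v Cech complex resolves $\mathbb Q_{\rm h}(X)$. The alternating part is a direct summand, and is again a resolution. Writing $S^k_T$ for the fibre powers, we obtain a resolution
\[
\cdots\to\mathbb Q_{\rm h}(S^2_T)^{\sgn}\to\mathbb Q_{\rm h}(S)\to\mathbb Q_{\rm h}(T)
\]
of $\mathbb Q_{\rm h}(T)/\mathbb Q_{\rm h}(X)$. As in Lemma~\ref{lem:alt}, the diagonals contribute nothing to the sign components. So the resolution is finite, and its $k$-th term may be taken relative to the diagonals.

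By stability, the complement of the diagonals in $S^k_T$ is empty or smooth of dimension $N-k$. For $k\le p$, the smooth variety $\widetilde W_k=W'_k\times_{H_k}\widetilde H_k$ is proper over $S^k_T$. It contains this open set with normal crossing boundary $E$.

Apply $R\mathrm{Hom}$ from the resolution to $\Omega^{N-p}_{\rm h}$, and also to the complex
\[
\Omega^{N-p}_{\rm h}\to\Omega^{N-p+1}_{\rm h}\otimes V\to\cdots\to\Omega^N_{\rm h}\otimes\Sym^pV,
\]
which starts in degree zero and maps to its first term. The differential is multiplication by the canonical element of $\Omega^1_T\otimes V$. Then dualise over $\cO_T$ into $\omega_T$. By (L4), the first construction gives $K^p$. We define $\bar K^p$ by the second.

The terms with $k>p$ vanish by (L4). For $k\le p$, the shift by the position $k$ in the resolution cancels the shift by the codimension $k$ in duality. Thus
\[
\gr_kK^p=R\Gamma\big(\widetilde W_k,\Omega^{p-k}(\log E)\big)^{\sgn},\qquad
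\gr_k\bar K^p=R\Gamma\big(\widetilde W_k,\textstyle\bigwedge^{p-k}\mathbb L\big)^{\sgn}.
\]
Here $\mathbb L$ is the cone of $V^*\otimes\cO\to\Omega^1_{\widetilde W_k}(\log E)$, and the exterior power is derived. Taking exterior powers of this triangle gives (c). The cotangent sequence of the smooth map $\widetilde W_k\to\widetilde H_k$ gives (a). The conormal sequence of $\widetilde W_k\subset\widetilde H_k\times T$ identifies $\mathbb L$ with the cone of $\cN^*\to\Omega^1_{\widetilde H_k}(\log E)$, which gives (b).
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

The assertion is unaffected by trivial factors, so we work in a model. Let $p<p_c$. By Lemma~\ref{lem:lc} and (L1), it suffices to show that $K^p$ is nonpositive: it is then the sheaf $\Omega^p(\log X)$, and has depth at least $N-p$.

Call a complex $\cE$ on $H_k$ \emph{admissible} if $R\Gamma(W_k,\cE)$ is nonpositive. By Proposition~\ref{prop:filtration}, it suffices to prove that
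\begin{equation}\label{eq:adm}
K^a_k\otimes\Sym^b\cN^*[b]\quad\text{is admissible for }k+a+b<p_c .
\end{equation}
By the Koszul resolution, its cohomology on $W_k$ is built from the complexes
\begin{equation}\label{eq:koszul}
R\Gamma\big(H_k,K^a_k\otimes(\cB^*)^{\otimes s}\big)[s]\otimes\cO_T,\qquad s\ge0.
\end{equation}
If $c=1$ or $k\le1$, then $\gamma$ is an isomorphism, and \eqref{eq:adm} follows from Lemma~\ref{lem:alt}. If $c=2$ or $k=2$, it follows from Lemma~\ref{lem:vanish}. This proves the theorem in corank at most two. For $c\ge3$ two cases remain.

In both we use $Y$ and \eqref{eq:ext}. On $Y\times_{H_{k-1}}W_{k-1}$, the tuple $\phi$ is a regular section of $\cL^{\oplus(c+1)}$, with zero scheme $Y\times_{H_k}W_k$. Let $\mathsf C$ be its Koszul complex. The term of $\mathsf C$ in degree $-j$ is a sum of copies of $\cL^{-j}$, for $0\le j\le c+1$. Twists of $\mathsf C$ by $\cO(1)$ refer to $H_{k-1}$.

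\subsection{Triple points}
For $k=3$ it suffices to show that $\cB^*(1)$ is admissible, since $\cO(1)$ is a summand of it. As in \eqref{eq:nested},
\[
R\Gamma(W_3,\cB^*(1))=R\Gamma(\mathsf C(1)).
\]
Let $N_Z$ be the normal bundle of the smooth centre $Z$. The cone of $\cO\to R\rho_*\cL^{-c-1}$ is built from $\omega_Z[1-c]$ and $\omega_Z\otimes N_Z[1-c]$. Now $Z$ is a divisor in the family of lines spanned by the subschemes of length two. So $N_Z$ is an extension of $\cO^c/\cO(-1)$ by $\cO(-2)$.

Together with \eqref{eq:push}, this shows that the direct image of $\mathsf C(1)$ on $W_2$ is built from complexes $\cO(i)[l]$ of two kinds: $i\ge0$ and $l\ge0$, or $i\ge-2$ and $l\ge2$. Both kinds are admissible by \eqref{eq:H2} and the Koszul resolution.

\subsection{Quadruple points}
For $k=4$ we must show that $K^0_4=\cO(1)$ is admissible. We now let $\rho:Y\to H_3\times\A$ be a log resolution of $\cI$, and put $\cL=\cI\cO_Y$. The kernel of the evaluation $\cI\to\cL$ at the moving point defines a proper map $\pi:Y\to H_4$, and \eqref{eq:ext} still holds.

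We claim that \eqref{eq:push} also holds. By duality and local vanishing, $R\rho_*\cL^{-j}$ is the derived dual of the multiplier ideal $\mathcal J(\cI^j)$ \cite[Ch.~9]{Laz}. A scheme of length three has embedding dimension at most two. So locally $\cI$ is the sum of the corresponding planar ideal and of $c-2$ independent coordinates. The planar ideal has log canonical threshold greater than $1$, because its blow-up is smooth with $\omega_\rho=\cL^{-1}$. Thresholds add for ideals in separate variables, so $\mathcal J(\cI^j)=\cO$ for $j<c$. It follows that $\mathcal J(\cI^c)\supset\cI$. Equality holds because $Z$ is reduced of codimension $c$. This proves the claim.

Choose $\widetilde H_4$ dominating $Y$. The isomorphism $\cO(1)\to K^0_4$ is given by alternants, so it factors as
\[
\cO(1)\to R\pi_*\big(\cL\otimes\rho^*\cO(1)\big)\to R\pi_*\rho^*\cO(1)\to R\nu_*\cO_{\widetilde H_4}\to K^0_4 .
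\]
Hence the identity of $R\Gamma(W_4,\cO(1))$ factors through the map induced by $\mathsf C\otimes\cL(1)\subset\mathsf C(1)$.

This inclusion factors through $\mathsf C'(1)$, where $\mathsf C'$ is obtained from $\mathsf C\otimes\cL$ by enlarging its degree-zero term from $\cL$ to $\cO$. By \eqref{eq:push}, the direct image of $\mathsf C'(1)$ on $W_3$ is built from the $\cO(1)[l]$ with $l\ge0$, and from $\cB^*(1)[2]$. We have just shown that these are admissible. Therefore $R\Gamma(W_4,\cO(1))$ is a summand of a nonpositive complex. \qed

\section{Proof of Theorem B}\label{sec:B}

Let $(c,p,k_0)$ be $(2,7,3)$ or $(3,5,2)$. In both cases the fibres of $H_{k_0}\to\A^{(k_0)}$ have dimension two over the small diagonal, and at most one elsewhere. For $k<k_0$ all fibres of $\gamma$ have dimension at most one. We show that the $k_0$-fold points give a nonzero submodule of $\cH^1K^p$ with small support.

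\emph{Step 1 (an equivariant model).} Take $D\ge\max(p,cd)$. Consider the pairs $(\phi,\zeta)$, where $\zeta$ is a finite, open and closed subscheme of $\{\phi_1=\dots=\phi_c=0\}$ of length $d^c$. They form an open subset of the relative Hilbert scheme. It is \'etale over $V$, because zero-dimensional complete intersections deform flatly. The torus $(\C^*)^2$ acts by
\[
x\mapsto tx,\qquad\phi_0\mapsto\lambda\phi_0(x/t),\qquad\phi_i\mapsto t^d\phi_i(x/t)\quad(i\ge1).
\]
It fixes the unique point $o$ over $(0,x_1^d,\dots,x_c^d)$.

Let $S$ be the locus $x\in\zeta$, $\phi_0(x)=0$. Its projection is finite, and is stable over $o$ by (M1). By Sumihiro's theorem, $o$ has an invariant affine neighbourhood $T$ over which it is stable. This is a model with the required local algebra at $o$. The whole fibre of $W_k$ over $o$ lies in $W'_k$.

\emph{Step 2 (the module and its support).} Write $K^p_{\le k_0}$ for the $k_0$-th step of the filtration, and put $Q=\cH^1K^p_{\le k_0}$. Consider \eqref{eq:koszul}, using Lemma~\ref{lem:alt} for $s=0$ and the fibre dimensions for $s\ge1$. It shows that the pieces with $k<k_0$ are nonpositive, and that $\gr_{k_0}\bar K^p$ lies in degrees at most one. By \eqref{eq:adm} and Proposition~\ref{prop:filtration}(c),
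\[
Q=\cH^1\gr_{k_0}K^p=\cH^1\gr_{k_0}\bar K^p=\cH^1\bar K^p_{\le k_0}.
\]

Regard $Q$ as a module on $\A^{(k_0)}\times T$. By \eqref{eq:koszul} it is supported over the small diagonal. The $K^a_{k_0}$ are vector bundles, so Proposition~\ref{prop:filtration}(a) shows that it is supported where $W'_{k_0}$ has fibres of positive dimension. Thus, over each point of its support in $T$, some branch of $F$ has an algebra with infinitely many quotients of length $k_0$.

This excludes all the $A_j$. For $k_0=3$ it also excludes $III_{2,2}$ and $I_{2,2}$. By (M4), the support of $Q$ in $T$ has codimension at least $p+2$.

\emph{Step 3 (the map $Q\to\cH^1K^p$ is nonzero).} By Proposition~\ref{prop:filtration}(b), the derived fibre $\bar K^p\otimes^L\C(o)$ has a finite filtration with quotients
\[
R\Gamma\big(H_k,K^a_k\otimes\Sym^b\cN^*\otimes\textstyle\bigwedge^j\cN^*\big)[b+j],\qquad k+a+b=p.
\]
As an equivariant bundle, $\cN^*=\bigoplus_{i=0}^c\cB^*\epsilon_i$. Here $\epsilon_0$ has weight $(1,0)$, the other $\epsilon_i$ have weight $(0,d)$, and the coordinates of $\A$ have weight $(0,1)$.

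Apart from the factors $\epsilon_i$, these quotients form a finite list which is independent of $d$. Their cohomology is finitely generated over $\C[\A^{(k)}]$, so its weights are bounded below. Hence, for $d\gg0$, no term containing one of $\epsilon_1,\dots,\epsilon_c$ contributes in weight $(1,0)$. The remaining terms of that weight contain $\epsilon_0$ exactly once. They are the weight-zero parts of
\[
P^{p-k}_k[1]\quad(j=1)\qquad\text{and}\qquad P^{p-k-1}_k[1]\quad(b=1),\qquad1\le k\le p.
\]

By Lemma~\ref{lem:P}(b), $H^2(P^{p-k_0}_{k_0})$ is one-dimensional in weight zero. This gives a class of total degree one. It is a permanent cycle, because $\bar K^p_{\le k_0}$ lies in degrees at most one. It can be a boundary only if $H^1(P^a_k)$ is nonzero in weight zero for some $k\ge k_0$ and $a\in\{p-k,p-k-1\}$. We check that this does not happen.
\begin{itemize}
\item Let $c=2$. For $k\le6$, Lemma~\ref{lem:P}(b) allows only $(k,a)=(2,2)$ and $(3,2)$, and neither is in our range. The case $(7,0)$ is covered by Lemma~\ref{lem:H1}.
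\item Let $c=3$. For $k\le3$ the weight-zero cohomology lies in even degrees, by Lemma~\ref{lem:P}(b). For $k=4,5$ we have $a\le1$, and Lemma~\ref{lem:H1} applies.
\end{itemize}
Therefore the map
\[
H^1\big(\bar K^p_{\le k_0}\otimes^L\C(o)\big)\to H^1\big(\bar K^p\otimes^L\C(o)\big)
\]
is nonzero. Its source is $Q\otimes\C(o)$, since $Q$ is the top cohomology sheaf. The induced nonzero map on $Q$ factors through $\cH^1K^p$.

\emph{Step 4 (depth).} By Steps~2 and~3, $\cH^1K^p$ has an associated prime $\fp\subset\fm_o$ of height at least $p+2$. It contains $G$. Localise at $\fp$. By (L1), $H^1_\fp(K^p)=0$. The truncation triangle and Lemma~\ref{lem:lc} then give an injection
\[
0\ne H^0_\fp(\cH^1K^p)\hookrightarrow H^2_\fp\big(\Omega^p(\log X)\big).
\]
So this reflexive module has depth exactly two at $\fp$. The property persists on passing to the analytic local ring and on adding trivial factors. \qed

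\section{From logarithmic forms to the Jacobian module}\label{sec:C}

\begin{proposition}\label{prop:criterion}
In the situation of \textup{(FNP)}, assume that $\pd\Omega^p(\log X)\le p$ for $p\le n-2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\pd\Omega^{n-1}(\log X)\le n-1$, then $M$ is free over $\cO_r$.
\item If $n\ge3$ and $\Omega^{n-1}(\log X)$ has depth two at a prime $\fp$ of height at least $n+1$, then $\fp$ is associated to $M$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\cD$ be the reflexive module of vector fields annihilating $G,v_1,\dots,v_r$. It fits in an exact sequence
\begin{equation}\label{eq:D}
0\to\cD\to\cO_T^{n+1}\to\cO_T\to\cO_T/J_y\to0.
\end{equation}
Let $U$ be the vector space with basis $dG/G,dv_1,\dots,dv_r$, and abbreviate $\Omega^p(\log X)$ to $\Omega^p$. The map $\xi\mapsto\iota_\xi\mathrm{vol}/G$ identifies $\cD$ with the submodule of $\Omega^{n+r}$ annihilated by exterior multiplication by $U$. We obtain a complex
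\begin{equation}\label{eq:res}
0\to\Sym^{n-1}U\otimes\Omega^0\to\cdots\to U\otimes\Omega^{n-2}\to\Omega^{n-1}\to\cD\to0.
\end{equation}
Its last map is multiplication by $\frac{dG}G\wedge dv_1\wedge\dots\wedge dv_r$. The others are Koszul differentials.

Off $\Supp M$, the functions $G$ and $\partial G/\partial v_i$ lie in $J_y$. So there are logarithmic vector fields dual to the basis of $U$. Contraction with them splits $\Omega^\bullet$ as $\bigwedge^\bullet U\otimes\Omega_0^\bullet$, where $\Omega^\bullet_0$ is their common kernel. Hence \eqref{eq:res} is exact there.

The support of $M$ has codimension at least $n+1$. Number the terms of \eqref{eq:res} from the right, giving $\cD$ the number $0$. At any prime of this support, the $i$-th term has depth at least $i+1$. For $i\le1$ this holds by reflexivity, and for $i\ge2$ by the hypothesis. By the acyclicity lemma, \eqref{eq:res} is exact.

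In case (a) we get $\pd\cD\le n-1$, and so $\pd\cO_T/J_y\le n+1$. Since $\pd\cO_T/J\le3$, it follows that $\pd M\le n+1$. Thus $\depth M\ge r$, and $M$ is free over $\cO_r$.

In case (b), the kernel of $\Omega^{n-1}\to\cD$ has projective dimension at most $n-2$, hence depth at least three at $\fp$. So $\depth\cD_\fp=2$. By \eqref{eq:D}, $\fp$ is associated to $\cO_T/J_y$. It is not associated to $\cO_T/J$, because its height exceeds three. Therefore it is associated to $M$.
\end{proof}

\begin{proof}[Proof of Corollary C]
A stable unfolding has the same corank as $f$, and $n-1<p_c$. Combine Theorem~A, Proposition~\ref{prop:criterion}(a) and (FNP).
\end{proof}

\section{Counterexamples in all remaining dimensions and coranks}\label{sec:D}

\subsection{Generic homogeneous germs}
\begin{lemma}\label{lem:generic}
Let $1\le c\le n\le14$. For generic forms $h_i$ of sufficiently large pairwise coprime degrees, the germ $h=(u,h_0,\dots,h_c)$ is $\cA$-finite.
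\end{lemma}
\begin{proof}
We restrict to the dense open set of tuples for which any $n$ of the $n+1$ components of $h$ vanish together only at $0$. Then $h$ is finite. At each $z\ne0$, two components of coprime degrees are nonzero. So $h$ is injective on each line through the origin, and the Euler vector at $z$ is not in the kernel of $dh$. Consequently the scheme-theoretic fibre over any $y\ne0$ embeds in $\mathbb P^{n-1}$.

Take at most $n+2$ points of this fibre. Let $\xi$ be the intersection of the fibre with their $l$-th infinitesimal neighbourhoods, with $l$ as in (M3). The length of $\xi$ is bounded in terms of $n$, so the forms of any large degree restrict onto $\cO_\xi$.

Modulo motions of the source points, the normal space to the contact class of the multijet is a quotient of
\[
\theta(h)\big/\big(th(\theta_n)+(h^*\fm_y+\fm^{l+1})\theta(h)\big).
\]
This is a quotient of $\cO_\xi^{c+1}$, so it is spanned by variations of the $h_i$. Thus the multijet map of the whole family is transverse to every contact class, and to every smooth contact-invariant stratum. By generic smoothness, a generic member satisfies the conditions of (M3) off the origin. In particular none of its fibres has $n+2$ points. Now apply (M2).
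\end{proof}

We shall deform such a germ as follows. Given polynomials $\psi_0,\dots,\psi_c$ vanishing at $0$ and a large integer $L$, consider the family
\begin{equation}\label{eq:family}
\Big(u,\ \big(h_i+\alpha\psi_i+\textstyle\sum_j\alpha_{ij}x_j^L\big)_{0\le i\le c}\Big).
\end{equation}
For generic parameters its only zero is the origin. Indeed, when $u=0$ and $x\ne0$, the $\alpha_{ij}$ move the $c+1$ values freely, while $x$ varies in dimension $c$.

\subsection{Proof of Theorem D}
Put $c_0=\min(c,3)$, $n_0=p_{c_0}+1$ and $e=n-n_0\ge0$.

\emph{Step 1 (torsion in dimension $n_0$).} Fix $d$ as in Theorem~B. Take $h$ as in Lemma~\ref{lem:generic}, with source dimension $n$, corank $c_0$ and degrees greater than $c_0d$. Call $e$ of its linear coordinates $s_1,\dots,s_e$. By the same lemma, we may assume that $h$ remains $\cA$-finite when any subset of the $s_j$ is set to zero.

Let $F$ be a stable unfolding of $h$, of large dimension and with parameters $w$, containing the family \eqref{eq:family} for $\psi=(0,x_1^d,\dots,x_{c_0}^d)$. Regard $F$ as an unfolding of the $n_0$-dimensional germ $h|_{s=0}$, with parameters $(s,w)$. Let $M$ be its Jacobian module.

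By Nakayama's lemma, the general member of \eqref{eq:family} has the local algebra of Theorem~B. So there are points arbitrarily near the origin over which $F$ is a monogerm as in that theorem. At these points $G$ is a zerodivisor on $M$, by Theorems~A and~B and Proposition~\ref{prop:criterion}(b). By coherence, the stalk of $M$ at the origin contains an element $\tau\ne0$ with $G\tau=0$.

\emph{Step 2 (a counterexample in dimension $n$).} Write $h(s,z)=(s,h_s(z))$, and put
\[
f(t,z)=\big(t,h_{(t_1^2,\dots,t_e^2)}(z)\big).
\]
This germ is quasihomogeneous of corank $c_0$. Consider a nonzero point of its target, and let $I=\{j:t_j=0\}$. Over this point, $f$ is an unfolding of a multigerm equivalent to one of $h|_{s_I=0}$ over a nonzero point. So it is stable there, and $f$ is $\cA$-finite.

The substitution $s_j=t_j^2+v_j$ turns $\mathrm{id}_{\C^e}\times F$ into a stable unfolding of $f$, with parameters $(v,w)$ and equation $G$. Its Jacobian module is
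\[
M'=\big(M\otimes_{\cO_T}\cO_{\C^e\times T}\big)\big/\big(t_j\,\partial G/\partial s_j\big)_{1\le j\le e}.
\]
Since $M'/(t)M'=M$, the element $\tau$ is nonzero in $M'$. It is killed by $G$. By (FNP), its support lies over the set of parameters with an unstable member. This is a proper analytic subset, because $n\le14$. Hence $M'$ has torsion over the parameter ring, and is not free. Since $\kappa=0$, (FNP) gives
\[
\Aecodim(f)>\mu_I(f).
\]

\emph{Step 3 (corank $c$).} As $c_0\le c$, we can write $f=(u,\psi_0,\dots,\psi_c)$ with $u\in\C^{n-c}$. Suppose that $f$ is $l$-determined. Now let $h$ be a germ of corank $c$ as in Lemma~\ref{lem:generic}, with all degrees greater than $l$. Take $L>l$ in \eqref{eq:family}. The general member of that family has the $l$-jet of $(u,\alpha\psi)$, so its multigerm over $0$ is equivalent to $f$.

Choose a stable unfolding of $h$ containing this family. If its Jacobian module were free over the parameter ring, it would also be free at all nearby points. Then (FNP) would give $\Aecodim(f)=\mu_I(f)$, because $\kappa$ vanishes for every equation of the image of $f$. This contradicts Step~2. So the module is not free. Since $h$ is quasihomogeneous, (FNP) gives $\Aecodim(h)>\mu_I(h)$. \qed

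\section{What remains open?}

Our proof gives no explicit bound for the degrees in Theorem~D, and it does not compute the difference $\Aecodim(h)-\mu_I(h)$. It would be interesting to know the smallest multiplicity of a corank-two counterexample $(\C^8,0)\to(\C^9,0)$. For $n\ge15$ and corank at least two, stable perturbations need not exist in general. That range lies outside the conjecture as stated, and we make no claim about it.

\end{document}
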